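# The Hall algebras of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the HOMFLY-PT skein algebra of a closed oriented surface of genus at least two is the spherical Hall algebra of its Fukaya category over any finite field, with the framing variable adjoined as a central unit.

## 1. Introduction

Since the work of Ringel [Ri], one way to explain a quantum algebra has been to find a category of which it is the Hall algebra. Morton and Samuelson [MS] identified the HOMFLY-PT skein algebra of the torus with a specialization of the elliptic Hall algebra. Through mirror symmetry, their theorem suggests that the skein algebra of every surface should be a Hall algebra of its Fukaya category.

Cooper and Samuelson [CS1, CS2] developed this idea for surfaces with marked boundary and computed the algebras of disks and annuli. For surfaces with boundary, Haiden [Ha] constructed a homomorphism from a $\mathbb Z$-graded Legendrian skein algebra to the Hall algebra. He proved it bijective for disks and injective for the annulus, and noted that the appearance of the HOMFLY-PT relations remained unexplained. These methods need a boundary, since a closed surface of higher genus has no line field, arc system or Liouville form. For such surfaces Bakhira and Cooper [BC] found evidence in the form of a grading on the skein algebra.

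This paper settles the closed case. Let $\Sigma$ be a closed oriented hyperbolic surface, and set
$$k=\mathbb F_q,\qquad v=\sqrt q,\qquad \mathbb K=\mathbb Q(v),\qquad R=\mathbb Z[z^{\pm1}].$$
The ring $R$ acts on $\mathbb K$ by $z=v-v^{-1}$. The Hall algebra of the Fukaya category of $\Sigma$ has a basis $u_X$ indexed by isomorphism classes of objects. Each nontrivial conjugacy class in $\pi_1\Sigma$ is $g=\gamma^n$ for a unique primitive oriented geodesic $\gamma$ and $n\ge1$. Set
$$\Theta_g:=z^{-1}\sum_p u_{(\gamma,\;k[t]/(p))},\tag{1.1}$$
where $p$ runs over the monic polynomials of degree $n$ with $p(0)\neq0$, and $t$ acts as the monodromy. The *spherical Hall algebra* $\mathcal H^{sph}(\Sigma)$ is the subalgebra generated by the $\Theta_g$. Fix a total order on the conjugacy classes.

**Theorem 1.1.** *For every prime power $q$ there is an isomorphism of $\mathbb K[a^{\pm1}]$-algebras*
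$$\mathrm{Sk}(\Sigma)\otimes_R\mathbb K\;\xrightarrow{\sim}\;\mathcal H^{sph}(\Sigma)[a^{\pm1}]$$
*which takes each essential oriented simple closed curve $\gamma$ to $\Theta_\gamma$. The ordered monomials in the $\Theta_g$ form a basis of $\mathcal H^{sph}(\Sigma)$. Its structure constants are Laurent polynomials in $z$ which do not depend on $q$.*

For example, suppose that simple geodesics $\alpha$ and $\beta$ meet once. The intersection point gives extensions in one direction only, and for the appropriate order the Hall product gives $\Theta_\alpha\Theta_\beta-\Theta_\beta\Theta_\alpha=z\Theta_{\alpha\beta}$. This is the skein relation at that point.

The proof has three steps.

1. In §3 the Gauss–Bonnet formula replaces the missing Liouville form and singles out a class of *admissible* link diagrams. In §4 a weighted count of bounding cochains on these diagrams is shown to satisfy the skein relation.
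2. In §5 admissible diagrams are reduced to products of standard knots, using only nonpositive powers of $a$. A closed surface may have too little area to perform the necessary Reidemeister moves, so they are performed in a tower of infinite cyclic covers.
3. These steps identify the Hall algebra with the limit of the skein algebra at $a=\infty$. In §6 the skein algebra is recovered from this limit.

Several ideas are borrowed. Counting bounding cochains, and transporting them along an action filtration, are due to Haiden [Ha] in the exact graded setting. Our phased curves are Seidel's balanced curves [Se2] with a choice of primitive. They lift to Legendrians in a circle bundle; compare [Sa, KPS]. The use of cyclic towers to choose crossings appears in the stackings of Louder and Wilton [LW].

## 2. Recollections and definitions

This section fixes conventions, defines the Hall algebra, and proves that the ordered monomials in the $\Theta_g$ are independent. Throughout, $S$ denotes a connected covering space of $\Sigma$, and $\omega$ is the hyperbolic area form.

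### 2.1. Skein algebras

The algebra $\mathrm{Sk}(S)$ is spanned over $R[a^{\pm1}]$ by the framed oriented links in $S\times\mathbb R$, drawn with the blackboard framing. The relations are $D_+-D_-=zD_0$, a positive curl equals $a$, and a split unknot equals $\delta=(a-a^{-1})/z$. The product $xy$ places $x$ above $y$.

Let $A_n$ be the closure of the positive braid $\sigma_1\cdots\sigma_{n-1}$ in the annulus, and let $A_{-n}$ be its reverse. By Turaev [Tu], the skein algebra of the annulus is the polynomial algebra on the $A_n$ with $n\ne0$. The closure of an $n$-braid is an $R$-combination of products $A_{n_1}\cdots A_{n_j}$ with $n_i>0$ and $\sum n_i=n$.

### 2.2. Phased curves

A *curve* $L$ is an immersion of a closed oriented $1$-manifold in $S$, and $|L|$ is its number of components. It is *generic* when its multiple points are transverse double points. Let $\kappa$ be the $1$-form on $L$ given by geodesic curvature times arc length. A *phase* is a function $\theta$ on $L$ with $d\theta=\kappa$. Geodesics have the phase $0$, and Hamiltonian deformations of phased curves are phased.

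A transverse intersection of branches $\beta$ and $\beta'$ gives a *generator* $x$ from $\beta$ to $\beta'$. Let $\epsilon\in(0,\pi)$ be the counterclockwise angle from the tangent line of $\beta$ to that of $\beta'$. The generator is *odd* if this rotation preserves the orientations, and *even* otherwise. For an integer $d$ of the parity of $x$, the *action* of $x$ in degree $d$ is
$$A(x,d):=\theta_{\beta'}-\theta_\beta-\epsilon+\pi(1-d).\tag{2.1}$$

A crossing $c$ carries an odd generator $x$ and an opposite even generator $x^*$. Its *height* is $h_c:=A(x,1)=-A(x^*,0)$. A generic phased curve with nonzero heights determines a link diagram, in which $c$ has the sign of $h_c$. When two phases differ greatly, the branch with the smaller phase lies on top.

A *polygon* is an immersed disk with convex corners, one of which is the output. Traverse its boundary counterclockwise. Each input corner gives the generator $x_i$ from the incoming side to the outgoing side. The output corner gives the generator $y$ in the other direction. For phased curves the Gauss–Bonnet formula reads
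$$A(y,d)=\sum_{i=1}^n A(x_i,d_i)+\text{area},\qquad d=2-n+\sum_i d_i.\tag{2.2}$$

When the curves carry local systems, a polygon is weighted by parallel transport and by the usual sign [Ab, Se2]. This sign has a factor $-1$ for each odd input which the boundary leaves against the orientation of the curve. It has one more if the output is odd and the boundary arrives there against the orientation.

A *cochain* $b$ on a curve with local system $(L,E)$ assigns a map between fibers of $E$ to each odd self-generator of positive height. Its curvature $m(b)$ is the count of polygons with all inputs weighted by $b$, and is a combination of even self-generators. The cochain is *bounding* if $m(b)=0$. Let $B(L)$ be the finite set of pairs $(E,b)$, where $E$ runs over representatives of the rank one local systems and $b$ is bounding. This set depends only on the diagram.

**Lemma 2.1.** *Let $L_0,\dots,L_n$ be phased curves in general position, with local systems and cochains $b_i$. Define operations $\mu^j$ by counting polygons with any number of extra corners weighted by the $b_i$. These sums are finite. They satisfy the $A_\infty$-relations with curvatures $m(b_i)$, including $\mu^1(m(b_i))=0$.*

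*Proof.* Eqn. (2.2) bounds both the area and the number of extra corners, which gives finiteness.

The relations follow as usual by pairing the two ways of cutting a disk with one reflex corner [Ch, Ab]. A term can be unpaired only if its two polygons both turn at the far end of their common side, at opposite generators of one crossing. The curves are distinct and the cochains are odd. So one of these two corners is the output, and all remaining corners are weighted by a cochain. Gluing then produces an immersed disk whose corners are all odd and of positive height. Gauss–Bonnet gives $\sum h_c=-2\pi-\text{area}$ for such a disk, so there is none. ∎

For bounding cochains we obtain a $\mathbb Z/2$-graded complex $CF(L,L')$. Set
$$r(L,L'):=\operatorname{rank}\big(\mu^1:CF^0(L,L')\to CF^1(L,L')\big).$$
The same polygons compute the corresponding differential of $CF(L',L)$, and the two matrices are negative transposes. Hence $r(L,L')=r(L',L)$.

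### 2.3. Fukaya categories

We use the balanced $\mathbb Z/2$-graded Fukaya category of $\Sigma$ over $k$ [Se2], with immersed curves and local systems as in [Ab, AS]. Its generating objects are the pairs $(\gamma,V)$ of a primitive oriented closed geodesic and a finite rank local system. By Eqn. (2.2), no Novikov variable is needed. Let $\mathcal F$ be the triangulated category of twisted complexes. We need two standard properties [Se1, §§12–13], [Se2], [AS, §2].

- **(F1)** Morphism spaces are finite dimensional, and the diagonal bimodule is quasi-isomorphic to its dual shifted by one.
- **(F2)** For a finite sequence of objects, the directed subcategory is computed by the polygon counts of §2.2 on small phased perturbations in general position. The identity between two nearby perturbations is the sum of their even intersection points near the diagonal.

Changing a spin structure only permutes the terms in Eqn. (1.1). Passing to the split closure does not change the subalgebra that the $\Theta_g$ generate.

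### 2.4. Hall algebras

Let $\xi\in\mathrm{Hom}^1(X,Y)$ have triangle $Y\to C(\xi)\to X$. Composition with $\xi$ gives maps
$$\mathrm{Hom}^0(X\oplus Y,X)\to\mathrm{Hom}^1(X\oplus Y,Y),\qquad \mathrm{Hom}^0(Y,C(\xi))\to\mathrm{Hom}^1(X,C(\xi)).$$
Let $\rho(\xi)$ be the sum of their ranks.

**Definition 2.2.** The *Hall algebra* $\mathcal H(\Sigma)$ has the $\mathbb K$-basis $u_X$, indexed by the isomorphism classes of $\mathcal F$, and the product
$$u_Xu_Y:=\sum_{\xi\in\mathrm{Hom}^1(X,Y)}v^{-\rho(\xi)}u_{C(\xi)}.$$

**Remark 2.3.** This is the twisted derived Hall product. In a $\mathbb Z$-graded $1$-Calabi–Yau category with finite total morphism spaces, let $\langle\,,\rangle_{\le0}$ be the truncated Euler form. Then
$$\rho(\xi)=\langle X\oplus Y,X\oplus Y\rangle_{\le0}-\langle C(\xi),C(\xi)\rangle_{\le0}.$$
After rescaling the basis, Def. 2.2 becomes Toën's product [To] twisted by $v^{\langle X,Y\rangle}$.

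The idea that this product survives in periodic Calabi–Yau categories is due to Gorsky and Haiden [GH]; see also the general construction in [HT]. Our exponent includes a secondary, Massey product, rank which does not appear in the formula displayed in the introduction of [GH]. We therefore prove associativity directly.

**Lemma 2.4.** *The algebra $\mathcal H(\Sigma)$ is associative.*

*Proof.* Work with twisted complexes over a minimal model. Let $r(X,Y)$ be the rank of the differential from $\hom^0(X,Y)$ to $\hom^1(X,Y)$. By minimality, (F1) induces isomorphisms of complexes, so $r(X,Y)=r(Y,X)$.

In a short exact sequence of complexes, such ranks add, up to the rank of the connecting map. Applying this in each variable gives
$$r(C(\xi),C(\xi))=r(X\oplus Y,X\oplus Y)+\rho(\xi).\tag{2.3}$$
Set $w_X=v^{-r(X,X)}u_X$. Each class $\xi$ has $q^{r(X,Y)}$ representatives, so $w_Xw_Y=\sum w_{C(\xi)}$, summed over all *cocycles*. Either bracketing of a triple product is therefore the sum of $w_C$ over all three-step twisted complexes with the given factors. ∎

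### 2.5. The spherical subalgebra

For a fixed simple geodesic, the sums in Eqn. (1.1) are the analogues for $\mathbb G_m$ of the standard spherical generators built from torsion sheaves on a curve; compare [BK].

**Proposition 2.5.** *The ordered monomials in the $\Theta_g$ are linearly independent.*

*Proof.* Distinct geodesic lines bound no bigons. So $\mathrm{Hom}^*((\gamma,V),(\gamma',V'))$ has a summand from transverse intersections, whose dimension depends only on the geodesics and the ranks. When $\gamma'=\gamma^{\pm1}$ there is a further summand, of dimension $2\dim\mathrm{Hom}_{k[t]}(V,V')$.

In degree zero, the maps of local systems on one oriented geodesic have action zero, and all other classes have action in $(0,\pi]$. By Eqn. (2.2), the latter form an ideal. Hence the isomorphism class of $\bigoplus_\gamma(\gamma,V_\gamma)$ determines each $V_\gamma$.

Write $e(X)=\dim\mathrm{Hom}^*(X,X)$. Let $C$ be an iterated extension of $X_1,\dots,X_j$ in which some extension class is nonzero, and let $X=\bigoplus X_i$. The long exact sequences give
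$$e(C)\le\dim\mathrm{Hom}^*(X,C)<e(X).$$

To a monomial $\mathbf m=\prod\Theta_{\gamma_i^{n_i}}$ associate the object
$$X_{\mathbf m}=\bigoplus_i\big(\gamma_i,k[t]/(t-1)^{n_i}\big).$$
It occurs in $\mathbf m$ with positive coefficient. It maximizes $e$ among the split terms, because $\dim\mathrm{Hom}(k[t]/p,k[t]/p')=\deg\gcd(p,p')$.

In a linear relation, choose $\mathbf m$ with $e(X_{\mathbf m})$ maximal. The object $X_{\mathbf m}$ can occur in a monomial of the relation only as a split term. The factors of a split term are cyclic modules, so each is then a single Jordan block, and that monomial is $\mathbf m$. ∎

## 3. Admissible diagrams

This section describes the diagrams of phased curves combinatorially. It then introduces the Legendrian relations and shows that they are compatible with products and cyclic covers.

### 3.1. Realization

Let $L$ be a curve with finitely many multiple points, and let $\theta$ be *any* function on $L$. Define heights by Eqn. (2.1), taking limits at tangencies. A *face* is a component of $S\setminus L$, and it is called compact when its closure is compact. For a compact face $F$ set
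$$\alpha(F):=\operatorname{area}(F)+\int_{\partial F}(d\theta-\kappa),$$
where the integral is over the edges of $F$.

**Definition 3.1.** The pair $(L,\theta)$ is *admissible* if $\alpha(F)>0$ for every compact face. A link diagram is *admissible* if its signs are those of the heights of a generic admissible pair.

Phased curves are admissible. For generic $L$, Gauss–Bonnet gives
$$\alpha(F)=\sum_{\text{even corners}}(h_c+\pi)-\sum_{\text{odd corners}}h_c-2\pi\chi(F).\tag{3.1}$$
The heights can be prescribed freely by the choice of $\theta$. So admissibility is invariant under isotopy, and the admissible height vectors on a generic curve form an open convex set.

**Lemma 3.2.** *An admissible pair is ambient isotopic to a phased curve with the same heights. Two generic phased curves with isotopic diagrams are joined by a path of phased curves with that diagram.*

*Proof.* Choose a compactly supported $1$-form $\eta$ on $S$ with the same edge integrals as $d\theta-\kappa$. The form $\omega+d\eta$ has integral $\alpha(F)>0$ over each compact face, and the other faces have infinite area. By relative de Rham theory we may alter $\eta$, keeping its edge integrals and the compactness of its support, so that $\omega+d\eta>0$.

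Moser's method gives an isotopy $\psi_t$, with velocity $V_t$, such that $\psi_t^*(\iota_{V_t}\omega)=\eta$. Let $\theta$ change at the rate at which the tangent vector rotates relative to parallel transport. Then the heights are constant, and $\partial_t(d\theta-\kappa)=-\eta|_L$. At $t=1$ all edge integrals of $d\theta-\kappa$ vanish. So $\theta$ can be corrected inside the edges to a phase.

The conditions on the heights and on $\eta$ are convex. The construction can therefore be made along an isotopy of curves, with $\eta=0$ at both ends. ∎

In particular, each component of an admissible diagram is admissible.

### 3.2. The Legendrian relations

Suppose that $D_+$ and $D_-$ are admissible. By convexity, there are admissible heights with $h_c=0$ and with the given signs elsewhere. Smoothing $c$ removes two even corners and lowers the total Euler characteristic of their faces by one. By Eqn. (3.1), $D_0$ is admissible.

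**Definition 3.3.** The $R$-module $\mathrm{Leg}(S)$ is generated by the isotopy classes of admissible diagrams, subject to the relations below.

- **(L1)** The two resolutions of an admissible pair with one simple tangency or one triple point, and with nonzero heights, are equal.
- **(L2)** $D_+-D_-=zD_0$ whenever $D_+$ and $D_-$ are admissible.
- **(L3)** $D=0$ if $B(D)$ is empty.
- **(L4)** $D\sqcup O=z^{-1}D$, where $O$ is a small figure eight with a negative crossing.

A move (L1) need not be an isotopy of links. For instance, it can remove two negative crossings. So we record the two classes of a diagram together. Let
$$M(S)\subset\mathrm{Sk}(S)\oplus\mathrm{Leg}(S)$$
be the $R[a^{-1}]$-span of the pairs $(D,D)$ with $D$ admissible, where $a^{-1}$ acts by zero on $\mathrm{Leg}(S)$.

**Lemma 3.4.** *Let $D$ and $D'$ be admissible diagrams on the same curve. In $M(S)$, the difference $D-D'$ is an $R$-combination of admissible diagrams. Each lies on a curve obtained by smoothing one crossing at which $D$ and $D'$ differ.*

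*Proof.* Apply the skein relation along a generic segment between height vectors for $D$ and $D'$. ∎

### 3.3. Products and covers

Let $p:S'\to S$ be an infinite cyclic cover. Choose $\tau:S'\to\mathbb R$ which increases by one under the generating deck transformation. The map $(x,t)\mapsto(p(x),t-\tau(x))$ embeds $S'\times(0,1)$ in $S\times\mathbb R$. It induces the *spiral map* $\mathrm{sp}:\mathrm{Sk}(S')\to\mathrm{Sk}(S)$.

**Lemma 3.5.** *The product and the spiral map induce a product on $M(S)$ and an $R[a^{-1}]$-linear map $\mathrm{sp}:M(S')\to M(S)$.*

*Proof.* Realize a diagram in $S'$ by a phased curve $(L,\theta)$ with generic projection. Give the projection the function $\theta+N\tau$ with $N\gg0$. Since $d\tau$ descends to a closed form, the numbers $\alpha(F)$ are unchanged. So the resulting diagram is admissible, and it represents $\mathrm{sp}(L)$.

By Lem. 3.2, two realizations are joined by a path. For a generic path and a single large $N$, the projections differ by moves (L1). Realizing the singular curves in (L1) and (L2) in the same way shows that these relations are preserved. So is (L4), since $O$ can be taken arbitrarily small.

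For (L3), attach to each crossing of the projection the jump of $\tau$ along its odd generator. This jump is nonnegative at positive crossings. So a polygon contributing to $m(b)$ at a crossing of $L$ has all jumps zero, and it lifts to $S'$. A bounding cochain on the projection therefore restricts to one on $L$.

The product is treated identically, with $S'=S\sqcup S$ and $\tau$ locally constant. ∎

## 4. The comparison map

This section shows that the Legendrian relations hold for a count of bounding cochains. To keep all intersections transverse, a curve with a bounding cochain is regarded as a module over a directed subcategory.

Fix a *test sequence* $\mathcal T$. This is a finite sequence of small phased perturbations of geodesics in $\Sigma$, in general position and with local systems. Let $\mathrm{Mod}(\mathcal T)$ be the $\mathbb K$-vector space on the quasi-isomorphism classes of modules over its directed $A_\infty$-category. Restriction of Yoneda modules gives a linear map
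$$\mathcal Y:\mathcal H(\Sigma)\to\mathrm{Mod}(\mathcal T).$$
By Lem. 2.1, a phased curve $L$ with a bounding cochain $b$ also gives a class $[L,b]\in\mathrm{Mod}(\mathcal T)$. The local system is omitted from the notation.

**Lemma 4.1.** *Given finitely many pairwise non-isomorphic objects of $\mathcal F$, there is a test sequence over which their modules are distinct.*

*Proof.* Choose $\mathcal T$ so that, for each ordered pair $X,X'$, it contains the factors of $X'$ followed by those of $X$. These give twisted complexes $T'\cong X'$ and $T\cong X$ such that all morphisms $T'\to T$ belong to the directed category.

An isomorphism between the modules of $X$ and $X'$ sends the identity in $\mathrm{Hom}(T,X)$ to some $f:X\to X'$. By naturality, composition with $f$ maps $\mathrm{Hom}(T',X)$ onto $\mathrm{Hom}(T',X')$. So $X'$ is a retract of $X$. By symmetry and (F1), $X\cong X'$. ∎

### 4.1. Nearby curves

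Let $K$ be a phased curve of one of the following types.

- **Type 0.** It is generic, with nonzero heights.
- **Type I.** It has one simple tangency or one triple point, and no height lies in $2\pi\mathbb Z$.
- **Type II.** It is generic, one crossing $c$ has height zero, and no other height lies in $2\pi\mathbb Z$.

Let $L$ and $L'$ be generic phased curves in general position, with phases close to that of $K$. In types 0 and I, both are $C^2$-close to $K$. In type II, $L$ is close to $K$ and has $h_c>0$, while $L'$ is close to the smoothing at $c$. Near $c$ it passes through the two odd quadrants without meeting $L$. In this type we consider only cochains on $L$ with $b_c\ne0$.

The intersections between parallel parts of $L$ and $L'$ are *Morse points*. We arrange that they occur on every component of $L'$ and stay away from all other intersections.

The *level* of a generator in a given degree is the limit of its action as $L$ and $L'$ approach $K$. Morse points have level zero in degrees $0$ and $1$. We consider elements
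$$f=f_0+f_+\in CF^0(L,L'),\tag{4.1}$$
where $f_0$ is supported on the even Morse points and invertible at each of them, and $f_+$ has positive level.

By Eqn. (2.2), inserting $b$, $b'$ or $f$ never lowers levels, and inserting a term of positive level raises them. The *leading part* of an operation is the part which preserves levels.

**Lemma 4.2.** *For $L$ and $L'$ sufficiently close to $K$, the following hold.*

1. *The level zero part of $\mu^1(f)$ vanishes exactly when $f_0$ comes from an isomorphism $\bar E\to E'$. Here $\bar E=E$ in types 0 and I. In type II, $\bar E$ is glued from $E$ by $b_c$ and $-b_c^{-1}$ along the two smoothed arcs.*
2. *Away from Morse points and $c$, the leading parts of $\mu^1$ and of composition with $f$ split over ordered pairs of branches through a multiple point. For a transverse pair, composition with $f$ is invertible. For a tangent pair, the local complexes are acyclic. This also holds when one branch belongs to a third curve avoiding the special point of $K$.*

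*Proof.* The polygons in question have arbitrarily small area, so they cover only faces which collapse onto the limiting graph.

For (1), they are the strips between consecutive Morse points. In type II a strip may turn at $c$, with weight $b_c$ forwards in one quadrant and weight $-b_c$ backwards in the other. Each odd Morse point receives two strips, with opposite signs. So the equations say that $f_0$ is flat.

For (2), the input and the output divide the boundary into two arcs. Collapse these to reduced paths in the limiting graph. Their union is null-homotopic there. At both corners they lie on different branches, so they cannot cancel each other. Hence both reduced paths are trivial, and the input and the output belong to the same pair of branches.

Without $f_0$, the only such polygon is the small bigon at a tangency. With $f_0$, a transverse pair has exactly one. It is the thin triangle from the crossing to the adjacent Morse point on the side fixed by the boundary orientation, and its weight is invertible. ∎

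**Lemma 4.3.** *In type 0, give $L$ and $L'$ the same local system and bounding cochain. Then the identity $f=f_0$ is a cocycle.*

*Proof.* A polygon with input $f_0$ begins as a thin strip. It ends either at the next Morse point or at the first extra corner, where its boundary turns across the strip. The strips cancel in pairs.

Each positive crossing gives two triangles with the same output, one turning on $L$ and one on $L'$. Their weights agree. In the first, the two sides which determine the sign are traversed in opposite directions. In the second they are the same side. So the two triangles have opposite signs. ∎

Let $f$ be any cocycle of the form (4.1), and let $T$ be a third curve with a bounding cochain. By Lem. 4.2(2), composition with $f$ is a quasi-isomorphism $CF(T,L)\to CF(T,L')$. It is an isomorphism when $T$ is transverse to $K$. By the $A_\infty$-relations it extends to a map of modules, so
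$$[L,b]=[L',b'].\tag{4.2}$$

Call a tangency *direct* when the two orientations agree.

**Corollary 4.4.** *Along a generic path of phased curves with fixed diagram and fixed $(E,b)\in B(L)$, the class $[L,b]$ is constant. For $T$ of rank one, $r(T,L)$ changes only at direct tangencies. It increases by one when two intersection points are born.*

*Proof.* Subdivide the path and use Lem. 4.3, inserting intermediate curves to put the Morse points in position. At a birth, the comparison map is an injective quasi-isomorphism. Its quotient is the two-term complex of the new bigon, whose differential goes from even to odd exactly when the tangency is direct. ∎

**Corollary 4.5.** *A phased curve $L$ in the hyperbolic plane with $B(L)\neq\emptyset$ has rotation number zero.*

*Proof.* Translate $L$ across a geodesic line $T$. The preceding arguments apply, since only a compact part of $T$ is involved. The rank $r(T,L)$ begins and ends at zero. Its total change is the signed count of direct tangencies, which is $\pm\operatorname{rot}L$. ∎

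### 4.2. The map $\Phi$

Let $L$ be generic, with no height in $2\pi\mathbb Z$, and let $(E,b)\in B(L)$. Let $L^+$ be a very small phased push-off with the same $(E,b)$ and with $2m$ Morse points. Set
$$\nu(L):=\sum_c\lceil h_c/2\pi\rceil,\qquad \rho(L,b):=r(L^+,L)-m+|L|,$$
$$\lambda(L,b):=\rho(L,b)-|L|-2\nu(L).$$

To see that the push-off is irrelevant, define
$$n_s(T,L):=\sum_{x\text{ odd}}\Big\lceil\frac{A(x,1)-s}{2\pi}\Big\rceil-\sum_{x\text{ even}}\Big\lfloor\frac{A(x,0)-s}{2\pi}\Big\rfloor,$$
with sums over the generators of $CF(T,L)$. By Eqn. (2.2), a birth adds $1$ to $n_s$ at a direct tangency and $0$ otherwise. So Cor. 4.4 gives
$$r-n_s\ \text{ is constant as long as no action is congruent to } s \bmod 2\pi.\tag{4.3}$$

For small $s>0$ and a much smaller push-off, $n_s(L^+,L)=2\nu(L)+m$. Thus $\lambda=r-n_s$ is independent of the push-off. It follows that $\rho(L,b)$ depends only on the diagram and on $(E,b)$.

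**Definition 4.6.** Put $w(L):=(q-1)^{-|L|}q^{-\nu(L)}$ and
$$\Phi(L):=z^{-|L|}\sum_{B(L)}v^{-\rho(L,b)}[L,b]=w(L)\sum_{B(L)}v^{-\lambda(L,b)}[L,b].$$

By Lem. 3.2 and Cor. 4.4, $\Phi$ is defined on isotopy classes of admissible diagrams in $\Sigma$.

### 4.3. Invariance

In type I let $B^\circ(L)=B(L)$ and $\varkappa=1$. In type II let $B^\circ(L)$ be the subset on which $b_c\neq0$, and let $\varkappa=1-q^{-1}$. Let $Z$ be the set of triples consisting of an element of $B^\circ(L)$, an element of $B(L')$, and a cocycle of the form (4.1) between them.

**Lemma 4.7.** *There is an integer $e$ such that every fiber of $Z\to B^\circ(L)$ has $q^e/w(L')$ elements, and every fiber of $Z\to B(L')$ has $\varkappa q^e/w(L)$ elements.*

*Proof.* Let $P^d(L')$ and $P^d(L,L')$ be spanned by the self-generators and the mixed generators of positive level in degree $d$. They vanish for large $d$. By Eqn. (2.1),
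$$\sum_{d\ge0}(-1)^d\dim P^{d+1}(L')=\nu(L').$$
Set $e:=\sum_{d\ge0}(-1)^d\dim P^d(L,L')$.

Fix $(E,b)$. By Lem. 4.2(1), $E'$ is determined and there are $(q-1)^{|L'|}$ choices of $f_0$. Consider the cone of the leading part of composition with $f_0$,
$$C^d=P^{d+1}(L')\oplus P^d(L,L'),\qquad d\ge0.$$
By Lem. 4.2(2), it is exact in positive degrees.

The unknown $(b',f_+)$ lies in $C^0$, and the error $(m(b'),\mu^1f)$ lies in $C^1$. Solve the equations in increasing order of level. If the error vanishes below some level, Lem. 2.1 says that its part at that level is a cocycle in $C$. The unknowns at that level enter this part through the differential of $C$. So the solutions at that level form a nonempty affine space over the kernel of the differential. The total dimension of these kernels is $\sum(-1)^d\dim C^d=\nu(L')+e$. This proves the first claim.

The second claim is symmetric in type I. In type II, the holonomy of $\bar E$ is, up to signs, given by a surjective homomorphism $(k^\times)^{|L|+1}\to(k^\times)^{|L'|}$ applied to $(E,b_c)$. So there are $(q-1)^{|L|+1}$ choices of $(E,b_c,f_0)$. The crossing $c$ has level zero, so $\nu(L)$ is replaced by $\nu(L)-1$. These two changes give the factor $\varkappa$. ∎

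**Lemma 4.8.** *For a triple in $Z$, one has $\lambda(L,b)=\lambda(L',b')$ in type I, and $\lambda(L,b)=\lambda(L',b')-1$ in type II.*

*Proof.* Choose $s>0$ smaller than the distance from the nonzero heights of $K$ to $2\pi\mathbb Z$. Next choose a generic Hamiltonian diffeomorphism $\psi$ which is small compared with $s$. Finally take $L$ and $L'$ much closer to $K$ than $\psi K$ is.

The curves $K$ and $\psi K$ are transverse and avoid each other's special points. So composition with $f$ and with $\psi f$ gives isomorphisms
$$CF(\psi L,L)\cong CF(\psi L,L')\cong CF(\psi L',L').$$
All three pairs have the same $r$ and the same $n_s$.

Now shrink $\psi$ towards the identity in the two outer pairs. Modulo $2\pi$, an action is the angle between two tangent vectors after each has been rotated by minus its phase. These rotated vectors remain close to those of $K$, even near a smoothed crossing. So no action crosses $s$ modulo $2\pi$, and Eqn. (4.3) applies.

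This proves the claim in type I. In type II we have $0<h_c<s$, so the two generators near $c$ contribute $1$ to $n_s(L^+,L)$ instead of $2$. Hence $\lambda(L,b)+1=\lambda(L',b')$. ∎

**Theorem 4.9.** *The map $\Phi$ descends to an $R$-linear map $\mathrm{Leg}(\Sigma)\to\mathrm{Mod}(\mathcal T)$.*

*Proof.* By Lem. 3.2, after perturbing heights, the relations (L1) and (L2) arise from curves of types I and II. Relation (L1) follows from Eqn. (4.2) and Lems. 4.7 and 4.8.

For (L2), the terms of $\Phi(D_+)$ with $b_c=0$ are exactly the terms of $\Phi(D_-)$. By the same lemmas, the remaining terms sum to
$$v(1-q^{-1})\Phi(D_0)=z\Phi(D_0).$$

Relation (L3) is immediate. For (L4), take $O$ disjoint from all other curves. Its two teardrops cancel for exactly one holonomy, so $B(O)$ is a point. Its height is just below $-2\pi$. By Eqn. (2.2), the only possible differential from even to odd in $CF(O^+,O)$ is between Morse points. This vanishes when there are two of them, so $\rho=0$. ∎

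### 4.4. Standard knots

For each primitive oriented geodesic $\gamma$ choose a small generic phased perturbation, called its *core*. Choose the cores in analytic families, so that the diagram of any finite set of them is eventually constant as the perturbations shrink. All crossings of a core are negative.

Rotating the tangent vector by $-\theta$ lifts a phased curve to a Legendrian in the unit tangent bundle, for the contact structure of the Levi-Civita connection. So the phased curves near a core are the Legendrians near the zero section of $J^1S^1$. The front $t\mapsto\varepsilon\cos(t/n)$, with $t\in\mathbb R/2\pi n\mathbb Z$, has Lagrangian diagram $A_n$.

The *standard knot* $K_{\gamma^n}$ is the resulting satellite of the core with pattern $A_n$. It is admissible. From now on, a *monomial* is an ordered product of standard knots.

**Proposition 4.10.** *For any conjugacy classes $g_1,\dots,g_j$, in any order,*
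$$\Phi(K_{g_1}\cdots K_{g_j})=\mathcal Y(\Theta_{g_1}\cdots\Theta_{g_j}).$$

*Proof.* Realize the factors as very thin braids along distinct copies of their cores, in general position. Suppose that the boundary of a polygon passes a braid crossing with weight $b$. Its possible routes are recorded by the matrices
$$\begin{pmatrix}b&1\\1&0\end{pmatrix}\ \text{forwards},\qquad \begin{pmatrix}0&1\\1&-b\end{pmatrix}\ \text{backwards}.$$
These are mutually inverse. So the polygon counts for $(K_{\gamma^n},E,b)$ are those for the core with a rank $n$ local system $V$. Every $b$ is bounding, since the core bounds no teardrop.

The monodromy of $V$ is the product of the $n-1$ matrices and the holonomy of $E$. It is a companion matrix. Thus $B(K_{\gamma^n})$ parameterizes the modules $k[t]/(p)$ of Eqn. (1.1), each once.

If the core has $i$ crossings, then for a push-off with two Morse points $CF(K_{\gamma^n}^+,K_{\gamma^n})$ has dimension $2n+2n^2i$. Its cohomology is $\mathrm{Hom}^*((\gamma,V),(\gamma,V))$, which has the same dimension. Hence $\rho(K_{\gamma^n},b)=0$.

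In the product, the positive mixed crossings are the odd generators from earlier factors to later ones. So its bounding cochains are twisted complexes on the objects just described. By (F2), $[L,b]$ is the restricted Yoneda module of this twisted complex.

Write $L=K_{g_1}L_1$. A bounding cochain consists of $b_0$ on $K_{g_1}$ and $b_1$ on $L_1$, giving objects $X$ and $Y$, together with a cocycle $\xi\in CF^1(X,Y)$. We claim that
$$\rho(L,b)=\rho(L_1,b_1)+2r(X,Y)+\rho(\xi).\tag{4.4}$$

For $\xi=0$ the complex $CF(L^+,L)$ splits into four summands, which proves the claim. For general $\xi$, move $L^+$ further from $L$ than the width of the braids. By Cor. 4.4, this changes $r(L^+,L)$ by an amount independent of $b$. The complex is now $CF(C(\xi)^+,C(\xi))$, and Lem. 4.3 identifies the triangle of $C(\xi)^+$ with that of $C(\xi)$. The argument for Eqn. (2.3) shows that $\xi$ raises the rank by $\rho(\xi)$. This proves Eqn. (4.4).

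Each class $\xi$ has $v^{2r(X,Y)}$ representatives. So Eqn. (4.4) reproduces Def. 2.2, and the result follows by induction on $j$. ∎

## 5. Reduction to standard knots

The goal of this section is Thm. 5.3, which says that the monomials span $M(\Sigma)$. We first treat disks and annuli, then diagrams close to geodesics, and finally arbitrary diagrams.

### 5.1. Disks and annuli

Let $U\subset S$ be the interior of a compact disk or annulus such that no component of $S\setminus U$ is compact. Give $U$ an exact area form, and let $\zeta$ be the vertical coordinate of a Legendrian in $U\times\mathbb R$. For $\theta=-N\zeta$, Stokes' theorem shows that $\alpha(F)$ is $N$ times the area of $F$ for this form, up to a bounded error.

So Lagrangian diagrams in $U$ are admissible. The same argument applies to singular projections. Legendrian isotopies therefore give equalities in $M(S)$, and Legendrian crossing changes give skein relations.

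A stabilization $D$ of a Legendrian $D'$ has a small negative curl. This curl is the only polygon with its output, so $B(D)=\emptyset$. Hence
$$D=a^{-1}D'\quad\text{in }M(S).\tag{5.1}$$

We use three published results.

- **de Graaf–Schrijver [GS].** A generic system of closed curves on a surface can be made minimally crossing by isotopies and Reidemeister moves which never add crossings.
- **Fuchs–Tabachnikov [FT].** For a Legendrian knot $D$ in $\mathbb R^3$ with its contact framing, the skein class of $D$ lies in $a^{-|\operatorname{rot}D|}R[a^{-1}]\cdot\emptyset$.
- **Rutherford [Ru, Lem. 3.2 and §4].** Write fronts as words in crossings $\sigma_i$, left cusps $l_i$ and right cusps $r_i$. Every front in $\mathbb R^3$ reduces to a multiple of the empty front by Legendrian isotopy, discarding stabilized fronts, removing split unknots, and exchanging $l_{i+1}\sigma_i$ with $l_i\sigma_{i+1}$ modulo fronts with fewer crossings.

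Rutherford's exchange follows from (L2). Indeed, $l_{i+1}\sigma_i$ is isotopic to $l_i\sigma_{i+1}\sigma_i^2$, and deleting $\sigma_i^2$ is a Legendrian crossing change. The smoothing replaces $\sigma_i^2$ by $\sigma_i$ or by $r_il_i$, according to the orientations. The results are isotopic to $l_{i+1}$ and $l_i$ respectively.

The constant term in $a$ of the skein class obeys the same rules [Ru, §4]. So a Legendrian knot over a disk has the same scalar value in $\mathrm{Leg}(S)$ as this constant term.

**Lemma 5.1.** *Let $D$ be an admissible diagram in $U$ which meets some cross-cut in at most $w$ points, where $w=0$ for a disk. In $M(S)$, $D$ is a combination of products $A_{n_1}\cdots A_{n_j}$ with $\sum|n_i|\le w$. The coefficients lie in $a^{-|\operatorname{rot}D|}R[a^{-1}]$.*

*Proof.* Use induction on the number of crossings, for all $S$ and $U$ together. Smoothing preserves $w$ and $\operatorname{rot}D$. By Lem. 3.4, we may therefore replace $D$ by any admissible diagram on the same curve. For each crossing number, treat the following cases in order.

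*Case 1. $D$ is an essential knot in an annulus.* Attach a band to the annulus and close the cross-cut through it. Apply [GS] to the two curves. Both sides of the band border boundary faces, so all moves take place in the annulus. They never increase $w$, and they end at the curve underlying some $A_n$ with $|n|\le w$.

Every essential knot projection, including one with a tangency or a triple point, has an embedded Legendrian lift. To see this, perturb the primitive of the area form and then add a closed form to make its period zero. So each move of type II or III is realized by a Legendrian isotopy, for suitable signs. A move of type I is realized by a stabilization. It changes the rotation number by one, and Eqn. (5.1) supplies the required factor $a^{-1}$.

*Case 2. $D$ is a knot in a disk.* Let $W$ be its winding number function. If $W$ takes both signs, choose an area form for which $W$ has integral zero. Then the curve has a Legendrian lift, and the claim follows from [FT] and [Ru] as above.

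Otherwise assume that $W\ge0$, the other case being symmetric. Eqn. (3.1) gives
$$\sum_F W(F)\alpha(F)=-2\pi\operatorname{rot}D,$$
so $\operatorname{rot}D<0$. By Cor. 4.5 and (L3), $D=0$ in $\mathrm{Leg}(S)$.

Cut $D$ at an outer edge and close the ends once around an annulus. The result $D^\circ$ is an essential knot with the same crossings. It is admissible in an annular cover of $\Sigma$, since its compact faces are faces of $D$. Its rotation number is $\operatorname{rot}D-1$.

In the skein algebra, $D^\circ=cA_1$ and $D=c\delta\cdot\emptyset$ for the same scalar $c$. Case 1 and Turaev's theorem give $c\in a^{-|\operatorname{rot}D|-1}R[a^{-1}]$, which proves the claim.

*Case 3. $D$ is a null-homotopic knot in an annulus.* The core of $U$ is nonzero in $H_1(S)$. In a suitable infinite cyclic cover, $D$ therefore lifts to a knot $D'$ in a disk, with no more crossings. Replace $D$ by $\mathrm{sp}(D')$, and use Case 2 and Lem. 3.5.

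*Case 4. $D$ has several components.* Replace $D$ by the product of its components. ∎

### 5.2. Thin diagrams

From now on, $S$ is obtained from $\Sigma$ by a finite sequence of infinite cyclic covers. Such covers project primitive classes to primitive classes. We take the cores and standard knots of $S$ to be lifts of those of $\Sigma$, and order them arbitrarily.

The *length* of a product of standard knots is the total length of the corresponding closed geodesics. For a diagram $D$, let $\ell(D)$ be the largest total length of the geodesic representatives of a curve obtained by smoothing some set of crossings. These numbers lie in a fixed closed discrete subset of $[0,\infty)$. Smoothing and lifting do not increase $\ell$, and the values of $\ell$ on the components of $D$ sum to at most $\ell(D)$.

**Lemma 5.2.** *Let $D$ be a product of standard knots of length $\ell$, or the spiral image of such a product. In $M(S)$, $D$ is a monomial of length $\ell$ plus an $R$-combination of admissible diagrams $D'$ with $\ell(D')<\ell$.*

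*Proof.* Draw $D$ as a union of closed braids, using one thin band around each core. Call a crossing *parallel* if it belongs to one of these braids, and *transverse* if it lies over a crossing of the cores. Keep the two kinds apart.

Smoothing a transverse crossing lowers $\ell$. To see this, let the perturbations and the widths tend to zero. Any further smoothing converges to a union of broken geodesics of total length $\ell$, which can be shortened if it has a corner. Suppose that it has none. Then, near each limit of transverse crossings, every strand leaves along the band by which it entered. Any two strands whose bands cross there must still cross. This is impossible, because one of these crossings was removed.

By Lem. 3.4, transverse crossings may now be changed freely among admissible diagrams. Within each band, the components of $D$ lie in separate layers. So $D$ may be replaced by a product of standard knots, and factors in different bands may be exchanged.

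It remains to exchange adjacent factors $K_{\gamma^n}$ and $K_{\gamma^m}$. Changing transverse crossings replaces their product by the Legendrian satellite of the core with pattern $A_nA_m$. Fronts without cusps in $J^1S^1$ are closed positive braids. Braid relations and cyclic rotations are Legendrian isotopies, and a crossing change gives $\sigma_i^2=1+z\sigma_i$. All of these hold in $M(S)$ after taking satellites.

So the satellite defines a trace on the Hecke algebra. The braids of $A_nA_m$ and $A_mA_n$ are conjugate there, so their satellites are equal. ∎

### 5.3. The tower argument

**Theorem 5.3.** *In $M(S)$, every admissible diagram $D$ is an $R[a^{-1}]$-combination of monomials of length at most $\ell(D)$. In $\mathrm{Sk}(S)$, every diagram $D$ is an $R[a^{\pm1}]$-combination of such monomials.*

*Proof.* We prove the first statement for all $S$ together. Use lexicographic induction on $\ell(D)$, the number of crossings, the number of components, and the number of compact faces. By Lem. 3.4, only the underlying curve matters. By Lem. 5.2, it suffices to express $D$ by products of standard knots of length at most $\ell(D)$, or by their spiral images.

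If $D$ has several components, replace it by their product and apply the induction hypothesis to each. So let $D$ be a knot, and let $U$ be a regular neighborhood of the union of $D$ and its compact faces. No component of $S\setminus U$ is compact, so $H_1(U)\to H_1(S)$ is injective. If $U$ is a disk, Lem. 5.1 applies.

*Suppose that $U$ is an annulus.* Let $D$ wind $n$ times. For a face $F$ in $U$, let $d(F)$ be the least number of edges crossed positively by a path from one boundary component to $F$. Let $p$ be the value of $d$ at the other boundary component. Some cross-cut then meets $D$ positively $p$ times and negatively $p-n$ times.

The boundaries of the regions $\{d<j\}$, for $1\le j\le p$, give edge-disjoint directed cycles in $D$, each of homology class $1$. The remaining edges form directed cycles of total class $n-p$. Every such decomposition is a smoothing. So $\ell(D)$ is at least $2p-n$ times the geodesic length of the core of $U$. Lem. 5.1 with $w=2p-n$ finishes this case.

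*Suppose that $H_1(U)$ has rank at least two.* There is a surjection $H_1(S)\to\mathbb Z$ which vanishes on $[D]$ but not on $H_1(U)$. Lift a phased realization of $D$ to a knot $D'$ in the associated cover.

We claim that $D'$ has fewer crossings, or the same number of crossings and fewer compact faces. If the crossing numbers agree, the translates of $D'$ are disjoint. No compact face of $D'$ contains a translate of $D'$. Otherwise a nontrivial deck transformation would map the union of $D'$ and its compact faces into itself, which is impossible for a compact set. So the compact faces of $D'$ map homeomorphically to distinct compact faces of $D$. They cannot exhaust them, since $U$ does not lift. This proves the claim.

The induction hypothesis applies to $D'$, and $\mathrm{sp}(D')$ has the same underlying curve as $D$. Lem. 3.5 completes the proof of the first statement.

The second statement follows from the same induction with admissibility ignored. In $\mathrm{Sk}(S)$ every crossing may be changed, every curl is a unit, and every knot in a disk is a scalar. ∎

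### 5.4. Independence

Bases of the following kind are due to Przytycki [Pr]. We include a short proof for closed hyperbolic surfaces, using the integration method of Kalfagianni and Lin [KL].

**Proposition 5.4.** *The monomials form an $R[a^{\pm1}]$-basis of $\mathrm{Sk}(\Sigma)$.*

*Proof.* They span by Thm. 5.3. Regard $\delta$ as a variable, and solve $a-a^{-1}=z\delta$ in $\mathbb Q[\delta][[z]]$ with $a\equiv1\bmod z$. This embeds $R[a^{\pm1}]$ in $\mathbb Q[\delta]((z))$. Let $V$ be the free $\mathbb Q[\delta]$-module on the monomials.

It suffices to construct an invariant $J$ of unframed links, with values in $V[[z]]$, which takes each monomial to its basis vector and satisfies
$$aJ(L_+)-a^{-1}J(L_-)=zJ(L_0),\qquad J(L\sqcup\bigcirc)=\delta J(L).$$
Each homotopy class of links contains one base link, consisting of a monomial and split unknots. The value of $J$ on it is prescribed.

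Suppose that $J$ is constructed modulo $z^n$. Then the required jump at a crossing change,
$$J(L_+)-J(L_-)=(a^{-2}-1)J(L_-)+a^{-1}zJ(L_0),$$
is known modulo $z^{n+1}$. Define $J$ modulo $z^{n+1}$ by summing jumps along a generic homotopy from the base link. We must check that the sum vanishes around loops in the space of smooth maps.

There are two strata of codimension two. Around a map with two double points, the sum vanishes by the skein relation modulo $z^n$. Around a map with a cusp it vanishes because $a^{-2}-1+a^{-1}z\delta=0$. So the sum is a homomorphism from the fundamental group of the mapping space to a torsion-free abelian group.

This fundamental group is the product of the centralizers of the components. For a trivial component, every element is represented by moving a small unknot without crossing changes. For a nontrivial component, rotation of the parameter generates a subgroup of finite index. So the homomorphism is zero.

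Relabelling homotopic components gives a homomorphism from a finite group, which is also zero. Both relations now hold modulo $z^{n+1}$ by construction. ∎

## 6. Proof of the main theorem

Let $\Lambda\subset\mathrm{Sk}(\Sigma)$ be the $R[a^{-1}]$-span of the admissible diagrams. It is a subalgebra by Lem. 3.5. It is free on the monomials by Thm. 5.3 and Prop. 5.4. We first identify its fiber at $a=\infty$, and then show that this fiber determines the skein algebra.

**Proposition 6.1.** *The assignment $K_g\mapsto\Theta_g$ defines an isomorphism of algebras*
$$\Psi:(\Lambda/a^{-1}\Lambda)\otimes_R\mathbb K\xrightarrow{\sim}\mathcal H^{sph}(\Sigma).$$

*Proof.* Define $\Psi$ linearly, by sending each monomial to the corresponding ordered product of the $\Theta_g$. It is injective by Prop. 2.5.

Let $x=K_{g_1}\cdots K_{g_j}$ be a product in any order. By Thm. 5.3, $x=\sum c_{\mathbf m}\mathbf m$ in $M(\Sigma)$, with $c_{\mathbf m}\in R[a^{-1}]$. Write $c^0_{\mathbf m}$ for the constant term. Then $x=\sum c^0_{\mathbf m}\mathbf m$ both in $\Lambda/a^{-1}\Lambda$ and in $\mathrm{Leg}(\Sigma)$. By Thm. 4.9 and Prop. 4.10,
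$$\mathcal Y(\Theta_{g_1}\cdots\Theta_{g_j})=\Phi(x)=\sum c^0_{\mathbf m}\Phi(\mathbf m)=\mathcal Y(\Psi(x))$$
for every test sequence. Only finitely many objects occur on the two sides, so Lem. 4.1 gives $\Psi(x)=\Theta_{g_1}\cdots\Theta_{g_j}$. Hence $\Psi$ is multiplicative and onto. ∎

Define $\bar D$ to be $(-1)^{|D|}$ times the diagram with all crossings changed. This gives an $R$-linear anti-involution of $\mathrm{Sk}(\Sigma)$ with $\bar a=a^{-1}$. Set
$$\mathrm{Sk}^0:=\Lambda\cap\bar\Lambda,$$
which is an $R$-subalgebra. The next proof is the triangularity argument familiar from canonical bases.

**Proposition 6.2.** *The natural maps*
$$\mathrm{Sk}^0\otimes_RR[a^{\pm1}]\to\mathrm{Sk}(\Sigma)\qquad\text{and}\qquad\mathrm{Sk}^0\to\Lambda/a^{-1}\Lambda$$
*are isomorphisms of algebras.*

*Proof.* Filter $\mathrm{Sk}(\Sigma)$ by the length of monomials. Changing transverse crossings turns the mirror image of $K_{\gamma^n}$ into the satellite of the core whose pattern is the mirror image of $A_n$. By §2.1, this pattern is an $R$-combination of products of the $A_i$.

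By the proof of Lem. 5.2 and the second part of Thm. 5.3, the bar map therefore preserves the filtration. On the monomials of each length it acts, modulo shorter ones, by a matrix over $R$. This matrix is invertible because the bar map is an involution.

We construct elements $\hat{\mathbf m}\in\mathrm{Sk}^0$, each equal to $\mathbf m$ plus shorter terms, by induction on length. By the previous paragraph, there is $\mathbf m^\dagger\in\bar\Lambda$ such that $\mathbf m^\dagger-\mathbf m$ is shorter than $\mathbf m$. Expand this difference in the elements already constructed, and write it as $x_{<0}+x_{\ge0}$ according to the powers of $a$. Then
$$\hat{\mathbf m}:=\mathbf m+x_{<0}=\mathbf m^\dagger-x_{\ge0}$$
lies in both $\Lambda$ and $\bar\Lambda$.

By triangularity, the $\hat{\mathbf m}$ form a basis of $\Lambda$ over $R[a^{-1}]$ and a basis of $\bar\Lambda$ over $R[a]$. So they form an $R$-basis of $\mathrm{Sk}^0$, and both claims follow. ∎

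*Proof of Thm. 1.1.* Props. 6.1 and 6.2 give
$$\mathrm{Sk}(\Sigma)\otimes_R\mathbb K\;\cong\;(\mathrm{Sk}^0\otimes_R\mathbb K)[a^{\pm1}]\;\cong\;\mathcal H^{sph}(\Sigma)[a^{\pm1}].$$
An essential simple closed curve satisfies $\gamma=K_\gamma=-\bar K_\gamma$. So it lies in $\mathrm{Sk}^0$ and maps to $\Theta_\gamma$. Finally, Prop. 6.1 identifies the ordered monomials in the $\Theta_g$ with the monomial basis of the $R$-algebra $\Lambda/a^{-1}\Lambda$, whose definition does not involve $q$. ∎

## Glossary of notation

| Symbol | Meaning | Location |
|---|---|---|
| $A(x,d)$, $h_c$ | action, height | §2.2 |
| $A_n$ | generators for the annulus | §2.1 |
| $\alpha(F)$ | area assigned to a face | §3.1 |
| $B(L)$ | rank one bounding cochains | §2.2 |
| $K_g$ | standard knot | §4.4 |
| $\ell(D)$ | largest length of a smoothing | §5.2 |
| $\mathrm{Leg}(S)$, $M(S)$ | modules of admissible diagrams | §3.2 |
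| $\Lambda$, $\mathrm{Sk}^0$ | subalgebras of $\mathrm{Sk}(\Sigma)$ | §6 |
| $\Phi$ | comparison map | Def. 4.6 |
| $r$, $\rho$, $\lambda$, $\nu$ | ranks and exponents | §§2.2, 2.4, 4.2 |
| $\mathrm{sp}$ | spiral map | §3.3 |
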